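\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\pf}[1][]{\noindent{\it Proof#1:\ }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbb E\,}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Leb}{\mathcal L}
\newcommand{\oZ}{\overline Z}
\newcommand{\uZ}{\underline Z}

\begin{document}
\title{Small Deviations and Exact Quantization Asymptotics\\ of Gaussian Random Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find the exact asymptotic behavior of the quantization error of an arbitrary infinite--dimensional Gaussian vector in an arbitrary separable Banach space. For every moment, the error of the best $n$--point codebook is equivalent to the inverse of the $\eps$--entropy at $\log n$. This quantity lies between $1$ and $\sqrt\ee$ times the radius of the centered ball of probability $1/n$. Both constants are optimal, and no regularity of the small deviation function is assumed. When this function grows like a power of $\log(1/\eps)$, the ratio tends to $\sqrt\ee$ in every norm.

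For the $N$--parameter fractional Brownian motion in $L_q(\R^N,\mu)$ we deduce a Zador--type formula valid for all finite compactly supported measures $\mu$. We also obtain the existence of the quantization constant for non--arithmetic self--similar measures and for the uniform norm.

The proofs rest on an action of the Ornstein--Uhlenbeck semigroup on codebooks and on a sharp inequality for randomly centered small balls.
\end{abstract}

\noindent{\bf Key words:} Gaussian random fields, small deviations, quantization, $\eps$--entropy, reverse hypercontractivity, fractional Brownian motion, self--similar measures.

\section{Introduction}

This paper determines how accurately a Gaussian random field can be described by one of $n$ prescribed functions, and relates the answer to its small deviations. Let $X\neq0$ be a centered Gaussian vector with law $\gamma$ in a real separable Banach space $E$. The cases to keep in mind are random fields viewed as elements of $L_q(\R^N,\mu)$ or of $C(T)$. The small deviation function
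$$
\ph(\eps):=-\log\P(\|X\|\le\eps)
$$
decreases continuously from $\infty$ to $0$, and we denote its inverse by $b$. Thus $b(\log n)$ is the radius of the centered ball of probability $1/n$. The quantization error of order $r\in(0,\infty)$ is
$$
e_{n,r}:=\inf\Big\{\big(\E\dist(X,C)^r\big)^{1/r}:\ C\subset E,\ \#C\le n\Big\}.
$$
We call $X$ infinite--dimensional if no finite--dimensional subspace carries $\gamma$. For positive functions, $f\sim g$ means $f/g\to1$, $f\preceq g$ means $\limsup f/g<\infty$, and $f\approx g$ stands for $f\preceq g\preceq f$. The next statement summarizes our general results. The function $D$ in it is defined in Section \ref{s:main}.

\begin{thm}\label{intro}
For every infinite--dimensional $X$ and every $r\in(0,\infty)$,
$$
e_{n,r}\sim D(\log n),\qquad\mbox{where}\qquad b\le D\le\sqrt\ee\;b
$$
and $D$ does not depend on $r$. Neither of the constants $1$ and $\sqrt\ee$ can be improved.
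\end{thm}

Quantization is one of the main reasons for studying small deviations. It is named as such by Lifshits, Linde and Shi \cite{LLS}, who found the order of $\ph$ for fractional Brownian fields in $L_q(\R^N,\mu)$ with self--similar $\mu$. Their paper is our starting point. The order of $\ph$ is by now well understood: Mourtada \cite{Mou} characterized it in general, up to unspecified constants, and Bilyk, Neumayer and Ullrich \cite{BNU} determined it for the Brownian sheet in the uniform norm.

Let us recall what is known about $e_{n,r}$. For a nondegenerate Gaussian vector in $\R^m$, Zador's theorem says that $n^{1/m}e_{n,r}$ converges, with a limit depending on $r$; see \cite{GL}. In infinite dimension the general tool has been the estimate of Dereich, Fehringer, Matoussi and Scheutzow \cite{DFMS}; see also \cite{GLP}. Under a regularity assumption on $\ph$ it reads
\begin{equation}\label{old}
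(1+o(1))\,b(\log n)\le e_{n,r}\le(2+o(1))\,b\big(\tfrac12\log n\big).
\end{equation}
This gives the order of $e_{n,r}$ when $\ph$ is of power type. For smooth fields, where $\ph$ grows like a power of $\log(1/\eps)$, the two sides of (\ref{old}) have different orders.

Exact asymptotics were obtained in two situations. In Hilbert spaces, Luschgy and Pag\`es \cite{LP} and Dereich \cite{Der} proved, under conditions on the eigenvalues, that the quantization error is equivalent to Shannon's distortion--rate function. For the one--parameter fractional Brownian motion in $L_q[0,1]$ and $C[0,1]$, Dereich and Scheutzow \cite{DS} proved that $(\log n)^He_{n,r}$ converges to a limit independent of $r$. The first result uses the independence of the Karhunen--Lo\`eve coordinates, and the second uses self--similarity. To our knowledge, no exact result was available for a general Gaussian vector, or for multi--parameter fractional Brownian motion in a non--Hilbert norm. Theorem \ref{intro} requires no such structure.

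\section{Main results}\label{s:main}

Let $I(X;Y)$ denote mutual information, $\KL(\cdot\,|\,\cdot)$ relative entropy, and $B(x,\eps)$ the closed ball in $E$. The $\eps$--entropy of $X$ in the sense of Kolmogorov \cite{Kol}, taken with an almost sure constraint as in \cite{PR}, and its inverse are
$$
R(\eps):=\inf\{I(X;Y):\|X-Y\|\le\eps\ \mbox{a.s.}\},\qquad
D(u):=\inf\{\eps>0:R(\eps)\le u\}.
$$
Here $Y$ runs over $E$--valued vectors defined jointly with $X$. Equivalently,
\begin{equation}\label{var}
R(\eps)=\inf_\nu\ \E\log\frac1{\nu(B(X,\eps))},
\end{equation}
where $\nu$ runs over probability measures on $E$. Indeed, if $\nu$ is the law of an admissible $Y$, then the conditional law $P_x$ of $Y$ given $X=x$ is carried by $B(x,\eps)$, whence $\KL(P_x|\nu)\ge-\log\nu(B(x,\eps))$. Conversely, given $\nu$, take $P_x=\nu(\,\cdot\,|B(x,\eps))$ and use $I(X;Y)\le\E\KL(P_X|\nu)$. Thus $R(\eps)$ is the value of a convex minimization problem.

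Our first result says that $R$ and $\ph$ differ only by a bounded change of the radius. There is no constant in front of $\ph$.

\begin{thm}\label{t:sqrte}
For every centered Gaussian vector and every $\eps>0$,
$$
\ph(\eps)\le R(\eps)\le\E\log\frac1{\gamma(B(X,\eps))}\le\ph(\eps/\sqrt\ee).
$$
In particular, $b\le D\le\sqrt\ee\,b$.
\end{thm}

The third quantity describes randomly centered small balls, which were studied by Dereich and Lifshits \cite{DL}. The upper estimate available there is asymptotically $2\ph(\eps/2)$.

The second result is a source coding theorem. In contrast to Shannon's theorem, a single sample is coded, and no long sequence of independent copies is involved.

\begin{thm}\label{t:code}
Let $X$ be infinite--dimensional. Then
$$
e_{n,r}\sim D(\log n),\qquad 0<r<\infty.
$$
Moreover, for every $c<1$,
\begin{equation}\label{strong}
\sup_{\#C\le n}\P\big(\dist(X,C)\le c\,D(\log n)\big)\to0 .
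\end{equation}
\end{thm}

For smooth fields the small deviations determine the quantization error exactly.

\begin{thm}\label{t:smooth}
Let $X$ be infinite--dimensional and let $\ph(\eps)-\ph(2\eps)$ be slowly varying at zero. This holds, for example, if $\ph(\eps)\sim c\,(\log(1/\eps))^\beta$ with $c>0$ and $\beta>1$. Then
$$
e_{n,r}\sim\sqrt\ee\;b(\log n),\qquad0<r<\infty.
$$
\end{thm}

Shannon's rate--distortion function $R_r(\eps)$ is defined like $R(\eps)$, but with the constraint $\E\|X-Y\|^r\le\eps^r$. In the case of power--type behavior it may replace $R$ in Theorem \ref{t:code}.

\begin{prop}\label{p:shannon}
If $R$ is regularly varying at zero with index $-a<0$, then $R_r\sim R$ for all $r\in(0,\infty)$.
\end{prop}

We apply these results to the $N$--parameter fractional Brownian motion $W=W_H$, $0<H<1$. This is the continuous centered Gaussian field on $\R^N$ with $W(0)=0$ and $\E|W(t)-W(s)|^2=|t-s|^{2H}$.

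Let $S_1,\dots,S_m$, $m\ge2$, be similarities of $\R^N$ with ratios $\lambda_j<1$, and let $\pi_j>0$ be weights with sum one. Let $\mu=\sum_j\pi_j\,\mu\circ S_j^{-1}$ be the associated self--similar probability measure and $T$ its support. We always assume the strong open set condition: the sets $S_j(\Omega)$ are disjoint subsets of some bounded open set $\Omega$ that meets $T$. A family of real numbers is called non--arithmetic if it lies in no discrete subgroup of $\R$.

\begin{thm}\label{t:ss}
Let $\mu$ be self--similar and $1\le q<\infty$. Define $\tau$ and $a$ by
\begin{equation}\label{tau}
\sum_{j=1}^m\big(\lambda_j^H\pi_j^{1/q}\big)^\tau=1,\qquad\frac1a=\frac1\tau-\frac1q .
\end{equation}
If the numbers $\log(\lambda_j^H\pi_j^{1/q})$ are non--arithmetic, then there is $\kappa_\mu\in(0,\infty)$ such that, for $W$ in $L_q(\R^N,\mu)$ and all $r$,
$$
e_{n,r}\sim\kappa_\mu\,(\log n)^{-1/a}.
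$$
\end{thm}

The next result is the counterpart of Zador's formula.

\begin{thm}\label{t:zador}
Let $1\le q<\infty$ and $1/\tau=H/N+1/q$. There is a constant $\kappa=\kappa(N,H,q)\in(0,\infty)$ with the following property. If $\mu$ is any finite compactly supported measure on $\R^N$ and $g$ is the density of its absolutely continuous part, then, for $W$ in $L_q(\R^N,\mu)$ and all $r$,
$$
\lim_{n\to\infty}(\log n)^{H/N}e_{n,r}=\kappa\Big(\int g(t)^{\tau/q}\,dt\Big)^{1/\tau}.
$$
\end{thm}

\begin{thm}\label{t:sup}
Let $T$ be self--similar with non--arithmetic $\log\lambda_j$, or let $T=[0,1]^N$. Then, for $W$ in $C(T)$, the sequence $(\log n)^{H/\dim T}e_{n,r}$ has a finite positive limit independent of $r$. Here $\dim T$ is the Hausdorff dimension.
\end{thm}

We do not compute the constants in the last three theorems, and we do not treat the arithmetic case.
\medskip

\noindent{\bf Problem:} Is the inverse of $R_r$ equivalent to $D$ for every infinite--dimensional Gaussian vector, without the assumption of Proposition \ref{p:shannon}?
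\medskip

Section \ref{s:up} contains the proof of Theorem \ref{t:sqrte}, and Section \ref{s:code} those of Theorem \ref{t:code} and Proposition \ref{p:shannon}. In Section \ref{s:low} we prove Theorem \ref{t:smooth} and the optimality of the constants, which completes Theorem \ref{intro}. Sections \ref{s:ss}, \ref{s:gen} and \ref{s:sup} deal with self--similar measures, general measures and the uniform norm.

\section{Upper estimates for the $\eps$--entropy}\label{s:up}

Let $\gamma_k$ be the standard Gaussian measure on $\R^k$ and $G$ a vector with law $\gamma_k$. We use a monotonicity along the heat flow that comes from symmetry and the Poincar\'e inequality. Nakamura and Tsuji \cite{NT} used a mechanism of this kind for the functional volume product.

\begin{prop}\label{p:heat}
For every symmetric convex body $K\subset\R^k$,
$$
\E\log\gamma_k(G+K)\ge\log\gamma_k(K/\sqrt\ee).
$$
\end{prop}

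\pf Put $U(t,x):=-\log\P(x+\sqrt t\,G\in K)$ for $t>0$. This function is smooth, even in $x$, and satisfies
$$
\partial_tU=\tfrac12\big(\Delta U-|\nabla U|^2\big).
$$
It is convex in $x$ by Pr\'ekopa's theorem. Differentiating the Gaussian kernel shows that $\nabla^2U=t^{-1}\mathrm{Id}-t^{-2}\Sigma$, where $\Sigma=\Sigma(t,x)$ is a covariance matrix. Hence
\begin{equation}\label{hess}
0\le\nabla^2U\le t^{-1}\mathrm{Id}.
\end{equation}
In particular $|\nabla U|\le|x|/t$, which justifies the differentiation below.

For $1\le t\le\ee$ set
$$
v(t):=t(1-\log t),\qquad g(t):=\E U\big(t,\sqrt{v(t)}\,G\big).
$$
Then $v(1)=1$, $v(\ee)=0$ and $1+v'=v/t$. With all functions evaluated at $(t,\sqrt v\,G)$, Gaussian integration by parts gives
$$
g'(t)=\E\partial_tU+\frac{v'}2\,\E\Delta U=\frac12\Big(\frac vt\,\E\Delta U-\E|\nabla U|^2\Big),\qquad1<t<\ee.
$$
Since $\nabla U$ is odd, it has mean zero. The Gaussian Poincar\'e inequality and (\ref{hess}) yield
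$$
\E|\nabla U|^2\le v\,\E\Tr(\nabla^2U)^2\le\frac vt\,\E\Delta U .
$$
Thus $g'\ge0$, so $\E U(1,G)=g(1)\le g(\ee)=U(\ee,0)$. This is the assertion.\qed

\pf[ of Theorem \ref{t:sqrte}] Anderson's inequality gives $\E\nu(B(X,\eps))\le\ee^{-\ph(\eps)}$ for every probability measure $\nu$. By Jensen's inequality and (\ref{var}), $\ph\le R$. The second inequality is (\ref{var}) with $\nu=\gamma$.

For the third one, choose $x_i^*\in E^*$ with $\|x\|=\sup_i|x_i^*(x)|$, and write
\begin{equation}\label{fin}
(x_1^*(X),\dots,x_m^*(X))=A_mG .
\end{equation}
Here $G$ is a standard Gaussian vector in some $\R^k$ that depends linearly on $X$, and $A_m:\R^k\to\R^m$ is injective; we take $m$ so large that $k\ge1$. Apply Proposition \ref{p:heat} to $K=\{z:\|A_mz\|_\infty\le\eps\}$. The cylinders $\{x:\max_{i\le m}|x_i^*(x)|\le\eps\}$ decrease to $B(0,\eps)$, and monotone convergence completes the proof.\qed

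\section{The coding theorem}\label{s:code}

The first part of this section contains two lemmas, from which Theorem \ref{t:code} is derived in the second part. The third part deals with errors of random size. Throughout, $1/2\le\rho^2<1$, $\rho>0$ and $\sigma:=\sqrt{1-\rho^2}$.

\subsection{Smoothing of codebooks}

For measurable $f:E\to[0,1]$ put
$$
P_\rho f(x):=\E f(\rho x+\sigma X),\quad\|f\|_p:=(\E f(X)^p)^{1/p},\quad\|f\|_0:=\exp\E\log f(X).
$$
We need the reverse hypercontractivity theorem of Borell \cite{Bor}.

\begin{fact}\label{borell}
If $-\infty<s<p<1$ and $\rho^2(1-s)\le1-p$, then $\|P_\rho f\|_s\ge\|f\|_p$.
\end{fact}

The statement passes from $\R^k$ to $E$ by conditioning $f+\delta$ on finitely many Gaussian coordinates and then letting $\delta\to0$. Liu, van Handel and Verd\'u \cite{LvHV} used reverse hypercontractivity to prove converses for product sources and channels. Here we use it in both directions of the coding theorem. This is possible because $P_\rho$ preserves the class of functions $x\mapsto\nu(B(x,\eps))$ and changes only the measure and the radius.

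\begin{lemma}\label{l:ou}
Let $\eps>0$ and $\theta:=\sigma^2/\rho^2$.
\begin{enumerate}
\item[\rm(a)] For every probability measure $\nu$ on $E$,
$$
\E\nu(B(X,\eps))^{\sigma^2}\le\exp\big(-\sigma^2R(\eps/\rho)\big).
$$
\item[\rm(b)] For every $n\ge1$ there is a set $C$ of at most $n$ points such that
$$
\P\big(\dist(X,C)>\eps/\rho\big)\le\big(2\,\ee^{R(\eps)}/n\big)^\theta .
$$
\end{enumerate}
\end{lemma}

\pf Let $f(x):=\nu(B(x,\eps))$. Let $\nu_\rho$ be the law of $(Y-\sigma X')/\rho$, where $Y$ and $X'$ are independent with laws $\nu$ and $\gamma$. Then
\begin{equation}\label{act}
\nu_\rho(B(x,\eps/\rho))=\P(\|Y-\sigma X'-\rho x\|\le\eps)=P_\rho f(x).
\end{equation}

(a) By Fact \ref{borell} with $(s,p)=(0,\sigma^2)$, followed by (\ref{act}) and (\ref{var}),
$$
\|f\|_{\sigma^2}\le\|P_\rho f\|_0\le\ee^{-R(\eps/\rho)}.
$$

(b) By (\ref{var}) we may choose $\nu$ with $\|f\|_0\ge\ee^{-R(\eps)}/2$. Fact \ref{borell} with $(s,p)=(-\theta,0)$ gives
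$$
\E(P_\rho f(X))^{-\theta}\le(2\ee^{R(\eps)})^\theta .
$$
Draw $n$ independent points from $\nu_\rho$. By (\ref{act}), all of them miss $B(X,\eps/\rho)$ with probability
$$
\E(1-P_\rho f(X))^n\le\E\ee^{-nP_\rho f(X)}\le\E(nP_\rho f(X))^{-\theta},
$$
where we used $\ee^{-x}\le x^{-\theta}$ for $\theta\le1$. Some realization of the points does at least as well.\qed

Thus a change of the radius by the factor $\rho$ reduces the gap between information and codebook size to an additive constant that does not depend on $X$. In infinite dimension, one more change of the radius absorbs every such constant.

\begin{lemma}\label{l:gain}
If $X$ is infinite--dimensional, then $R(\eps)-R(\eps/\rho)\to\infty$ as $\eps\to0$.
\end{lemma}

\pf Write $X=\rho X_1+\sigma X_2$ with independent copies $X_1,X_2$ of $X$. Let $\|X-Y\|\le\eps$, and realize $Y$ so that it is conditionally independent of $(X_1,X_2)$ given $X$. The chain rule and the independence of $X_1$ and $X_2$ give
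$$
I(X;Y)=I(X_1,X_2;Y)=I(X_2;Y)+I(X_1;Y,X_2).
$$
The vector $(Y-\sigma X_2)/\rho$ is within $\eps/\rho$ of $X_1$, so the last term is at least $R(\eps/\rho)$. Since $R$ is finite by Theorem \ref{t:sqrte}, it suffices to show that $I(X_2;Y_k)\to\infty$ whenever $\|X-Y_k\|\le\eps_k\to0$.

The pairs $(X_2,Y_k)$ converge in law to $(X_2,X)$. By lower semicontinuity of relative entropy, $\liminf I(X_2;Y_k)\ge I(X_2;X)$. For every $m$ there are $m$ continuous linear functionals that are independent and standard normal under $\gamma$. Applying them to $X_2$ and $X$ produces $m$ independent normal pairs with correlation $\sigma$. Hence $I(X_2;X)\ge m\log(1/\rho)$ for all $m$.\qed

\subsection{Proof of Theorem \ref{t:code}}

Write $D_n:=D(\log n)$ for $n\ge2$. By Theorem \ref{t:sqrte}, $D_n>0$ and $D_n\to0$.
\medskip

\noindent{\it Step 1. Lower estimate.} Let $\#C\le n$ and let $\nu$ be uniform on $C$. On the event $\{\dist(X,C)\le\eps\}$ we have $\nu(B(X,\eps))\ge1/n$. Lemma \ref{l:ou}(a) with $\eps=\rho^3D_n$ gives
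$$
\P\big(\dist(X,C)\le\rho^3D_n\big)\le\exp\big(\sigma^2[\log n-R(\rho^2D_n)]\big).
$$
By the definition of $D$, $R(\rho D_n)>\log n$. So the right--hand side tends to zero by Lemma \ref{l:gain}. Since $\rho$ may be taken close to one, (\ref{strong}) follows, and with it $\liminf e_{n,r}/D_n\ge1$.
\medskip

\noindent{\it Step 2. Upper estimate.} To control the moments we combine codebooks of all coarser scales. Fix $0<\eta\le1/2$ and choose $M\ge2$ with
$$
\omega:=(16\,\ee^{-M})^\theta\le\eta\rho^{4r}.
$$
By Lemma \ref{l:gain} there is $\eps_*>0$ such that $R(\eps)-R(\eps/\rho)\ge M$ for $\eps\le\eps_*$. Put $\eps_j:=D_n\rho^{-j-1}$, and let $J$ be the largest index with $\eps_J\le\eps_*$. For large $n$ we have $J\ge1$. Since $R(\eps_0)\le\log n$,
$$
0\le R(\eps_j)\le\log n-jM,\qquad1\le j\le J.
$$
In particular $n\ge4^j$, so the integer part $n_j$ of $2^{-j-1}n$ is at least $2^{-j-2}n$. Lemma \ref{l:ou}(b) provides sets $C_j$ of at most $n_j$ points with
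$$
\P(\dist(X,C_j)>\eps_{j+1})\le\big(2^{j+3}\ee^{-jM}\big)^\theta\le\omega^j,\qquad1\le j\le J.
$$
The set $C:=\{0\}\cup C_1\cup\dots\cup C_J$ has at most $n$ points, and $\dist(X,C)\le\|X\|$. Using the Cauchy--Schwarz inequality on the event $\{\dist(X,C)>\eps_{J+1}\}$, we obtain
$$
\E\dist(X,C)^r\le\eps_2^r+\sum_{j=1}^{J-1}\eps_{j+2}^r\,\omega^j+\big(\E\|X\|^{2r}\big)^{1/2}\omega^{J/2}.
$$
The sum is at most $2\eta\,\eps_2^r$. From $\eps_{J+1}>\eps_*$ we get
$$
\omega^{J/2}\le\rho^{2rJ}\le\big(D_n/(\rho^2\eps_*)\big)^{2r}=o(D_n^r).
$$
Hence $\limsup e_{n,r}/D_n\le\rho^{-3}(1+2\eta)^{1/r}$. Let $\eta\to0$ and $\rho\to1$.\qed

\subsection{Errors of random size}

Let $K$ be the closed unit ball of an equivalent norm on $E$, or let $K=E$. Write $R[K]$ for the infimum of $I(X;Y)$ subject to $X-Y\in K$ a.s. In particular $R[E]=0$.

\begin{lemma}\label{l:mix}
Let $K_1,\dots,K_M$ be such sets, and let $X-Y\in K_\iota$ a.s.\ for some random index $\iota$. Then
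$$
I(X;Y)\ge\E R[K_\iota/\rho]-2\sigma^{-2}\log M .
$$
\end{lemma}

\pf We may assume $I(X;Y)<\infty$. Let $\nu$ be the law of $Y$ and $f_l(x):=\nu(x-K_l)$. The law of $(X,Y)$ is absolutely continuous with respect to $\gamma\otimes\nu$, so $f_\iota(X)>0$ a.s. The function
$$
h(x,y):=\sum_{l:\,f_l(x)>0}\mathbf 1_{K_l}(x-y)/f_l(x)
$$
has integral at most $M$ with respect to $\gamma\otimes\nu$. The variational formula for relative entropy gives
$$
I(X;Y)\ge\E\log h(X,Y)-\log M\ge-\E\log f_\iota(X)-\log M .
$$
Lemma \ref{l:ou}(a), applied to each of the norms, yields $\E\sum_l(f_l(X)\,\ee^{R[K_l/\rho]})^{\sigma^2}\le M$. By Jensen's inequality,
$$
\E\log f_\iota(X)+\E R[K_\iota/\rho]\le\sigma^{-2}\log M .
$$
Combining the last two displays proves the lemma.\qed

\pf[ of Proposition \ref{p:shannon}] Clearly $R_r\le R$. Let $\xi:=\|X-Y\|/\eps$ satisfy $\E\xi^r\le1$, and fix an integer $J$. Apply Lemma \ref{l:mix} to the balls $B(0,j\eps/J)$, $1\le j\le J^2$, and to $E$, with $K_\iota$ the smallest of these sets containing $X-Y$. If $\xi\le J$, its radius is at most $(\xi+1/J)\eps$. By regular variation, uniformly in $Y$,
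$$
I(X;Y)\ge R(\eps)\Big(\rho^a\big[\E(\xi+1/J)^{-a}-J^{-a}\big]-o(1)\Big).
$$
By Jensen's inequality, $\E(\xi+1/J)^{-a}\ge(\E(\xi+1/J)^r)^{-a/r}$. This is at least $1-o(1)$ as $J\to\infty$, uniformly in $\xi$. Let $J\to\infty$ and $\rho\to1$.\qed

\section{Lower estimates for the $\eps$--entropy}\label{s:low}

\subsection{Proof of Theorem \ref{t:smooth}}

We use two known results for a symmetric convex body $K\subset\R^k$.

\begin{fact}\label{facts}
{\rm(a)} {\rm(\cite{CFM})} The function $s\mapsto\log\gamma_k(\ee^sK)$ is concave.

{\rm(b)} {\rm(\cite{Caf})} There is a $1$--Lipschitz map $\Psi:\R^k\to K$, the gradient of a convex function, that sends $\gamma_k$ to $\gamma_k(\,\cdot\,|K)$.
\end{fact}

By (a) and the approximation (\ref{fin}), $\ph(\ee^s)$ is convex in $s$. Put
$$
d(\eps):=\frac{\ph(\eps)-\ph(2\eps)}{\log2}.
$$

\begin{prop}\label{p:low}
For all $\eps,\delta>0$ and $t>1$,
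$$
R(\eps)\ge\ph\Big(\frac\eps{\sqrt t}+\delta\Big)-\frac{d(\delta/2)}2\Big(\log t-1+\frac1t\Big).
$$
\end{prop}

\pf Use (\ref{fin}), and let $\ph_m(\delta):=-\log\P(\|A_mG\|_\infty\le\delta)$, so that $\ph_m\to\ph$ pointwise. Let $\Psi$ be the map of Fact \ref{facts}(b) for $K=\{\|A_m\cdot\|_\infty\le\delta\}$. Put $h:=G-\Psi(G)$ and $Q:=\mathrm{Id}-\nabla\Psi(G)$. The matrix $Q$ is symmetric with $0\le Q\le\mathrm{Id}$, and $\E\Psi(G)=0$ by symmetry.

Differentiation with respect to the dilation gives $-\delta\ph_m'(\delta)=k-\E|\Psi(G)|^2$. By the Poincar\'e inequality, $\E|\Psi(G)|^2\le\E\Tr(\nabla\Psi)^2\le\E\Tr\nabla\Psi$. Together with Fact \ref{facts}(a), this yields
\begin{equation}\label{trace}
\E\Tr Q\le-\delta\ph_m'(\delta)\le\frac{\ph_m(\delta/2)-\ph_m(\delta)}{\log2}.
\end{equation}
Integration by parts and the Poincar\'e inequality also give
$$
\E\langle G,h\rangle=\E\Tr Q,\qquad\E|h|^2\le\E\Tr Q^2\le\E\Tr Q .
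$$

Let $\alpha:=1-1/\sqrt t$ and $V:=G-\alpha h=G/\sqrt t+\alpha\Psi(G)$. The map $G\mapsto V$ is a bi--Lipschitz bijection with Jacobian matrix $\mathrm{Id}-\alpha Q$. By convexity, $-\log\det(\mathrm{Id}-\alpha Q)\le-\log(1-\alpha)\Tr Q$. A change of variables shows that the law $P_V$ of $V$ satisfies
\begin{align}
\KL(P_V|\gamma_k)&=\E\Big[-\log\det(\mathrm{Id}-\alpha Q)-\alpha\langle G,h\rangle+\frac{\alpha^2}2|h|^2\Big]\nonumber\\
&\le\Big(-\log(1-\alpha)-\alpha+\frac{\alpha^2}2\Big)\E\Tr Q
=\frac12\Big(\log t-1+\frac1t\Big)\E\Tr Q .\label{kl}
\end{align}

Now let $\|X-Y\|\le\eps$. Given $Y$, the vector $A_mV$ lies in the $\ell_\infty$--ball with center $(x_i^*(Y)/\sqrt t)_{i\le m}$ and radius $\eps/\sqrt t+\delta$. By Anderson's inequality, the conditional law of $V$ is therefore carried by a set of $\gamma_k$--measure at most $\exp(-\ph_m(\eps/\sqrt t+\delta))$. Since $V$ is a function of $X$,
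$$
I(X;Y)\ge I(V;Y)=\E\KL(P_{V|Y}|\gamma_k)-\KL(P_V|\gamma_k)\ge\ph_m\Big(\frac\eps{\sqrt t}+\delta\Big)-\KL(P_V|\gamma_k).
$$
Insert (\ref{kl}) and (\ref{trace}), and let $m\to\infty$.\qed

\pf[ of Theorem \ref{t:smooth}] The function $d$ is slowly varying. Since $\ph(\ee^s)$ is convex, its one--sided slopes at $s=\log\eps$ lie between $-d(\eps/2)$ and $-d(\eps)$. Hence, for fixed $\lambda>0$,
\begin{equation}\label{pi}
\ph(\lambda\eps)=\ph(\eps)+d(\eps)\big(\log(1/\lambda)+o(1)\big).
\end{equation}
Proposition \ref{p:low} with $\delta=\eta\eps$ now gives
$$
R(\eps)\ge\ph(\eps)+d(\eps)\Big(\frac12-\frac1{2t}-\log(1+\eta\sqrt t)+o(1)\Big).
$$
Fix $0<c<\sqrt\ee$. Choose first $t$ large and then $\eta$ small, and compare with (\ref{pi}). We obtain $R(\eps)\ge\ph(\eps/c)$ for small $\eps$, that is, $D(u)\ge c\,b(u)$ for large $u$. By Theorem \ref{t:sqrte}, $D\sim\sqrt\ee\,b$, and Theorem \ref{t:code} applies.

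Finally, if $\ph(\ee^{-s})\sim cs^\beta$, then convexity and the monotone density theorem give $d(\ee^{-s})\sim c\beta s^{\beta-1}$. So $d$ is slowly varying in this case.\qed

\subsection{Optimality of the constants}

Let $\xi_j$ be independent standard normal variables.

The constant $\sqrt\ee$ is attained in every infinite--dimensional Banach space. Take a normalized basic sequence $(x_j)$, with coordinate functionals bounded by $L$, and let $X=\sum_j2^{-j}\xi_jx_j$. Then
$$
\prod_j\P\big(|\xi_j|\le2^{j}\eps/(2j^2)\big)\le\P(\|X\|\le\eps)\le\prod_j\P\big(|\xi_j|\le2^jL\eps\big).
$$
Both products give $\ph(\eps)\sim(\log(1/\eps))^2/(2\log2)$, so Theorem \ref{t:smooth} applies.

The constant $1$ is attained by $X=(\sqrt{v_j}\,\xi_j)_{j\ge2}$ in $\ell_2$, where $v_j=1/(j\log^2j)$. The tail sums $w_m:=\sum_{j>m}v_j$ satisfy $w_m\sim1/\log m$. Quantize each of the first $[\log n/\log\log n]$ coordinates with $[\log n]$ points, and replace the others by zero. This gives $e_{n,2}^2\le(1+o(1))/\log\log n$. On the other hand, the inequality $\ee^{-x}\le1-x+x^2/2$, $x\ge0$, and Chernoff's bound give
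$$
\P\Big(\sum_{j>m}v_j\xi_j^2\le(1-\eta)w_m\Big)\le\exp\Big(-\frac{\eta^2w_m^2}{6\sum_{j>m}v_j^2}\Big)\le\exp\Big(-\frac{\eta^2w_m}{6v_m}\Big)\le\ee^{-m}
$$
for large $m$. Thus $b(m)^2\ge(1-\eta)w_m$, and consequently $e_{n,2}\sim b(\log n)$. This completes the proof of Theorem \ref{intro}.
\medskip

\noindent{\bf Remark:} For Brownian motion in $C[0,1]$ one has $b(u)\sim\pi/\sqrt{8u}$. The limit of $\sqrt{\log n}\;e_{n,r}$ therefore lies between $\pi/\sqrt8$ and $\pi\sqrt{\ee/8}<1.84$, whereas (\ref{old}) gives the upper bound $\pi$.

\section{Self--similar measures}\label{s:ss}

By Theorem \ref{t:code} it is enough to study the $\eps$--entropy. We write $R_X$ for that of a vector $X$, and $R_\mu$ for that of $W$ in $L_q(\R^N,\mu)$. All measures on $\R^N$ are finite and compactly supported. The existence of constants will come from subadditivity, as it does in \cite{DS} for one parameter.

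\begin{lemma}\label{l:rules}
\begin{enumerate}
\item[\rm(a)] If $X,X'$ are jointly Gaussian in $E$, then $R_{X+X'}(\eps+\delta)\le R_X(\eps)+R_{X'}(\delta)$.
\item[\rm(b)] If $\mu_1,\dots,\mu_k$ are mutually singular with sum $\mu$, and $\sum_i\eps_i^q=\eps^q$, then $R_\mu(\eps)\le\sum_iR_{\mu_i}(\eps_i)$.
\item[\rm(c)] If $S$ is a similarity with ratio $\lambda>0$, and $c>0$, then for $\eps>0$ and $0<\delta<1/2$,
$$
R_{c\,\mu\circ S^{-1}}(\eps+\delta)\le R_\mu\big(\eps/(c^{1/q}\lambda^H)\big)+C\log(1/\delta),
$$
with $C$ independent of $\eps$ and $\delta$.
\end{enumerate}
\end{lemma}

\pf If each $Y_i$ is generated from $X_i$, independently given $(X_1,\dots,X_k)$, then
$$
I(X_1,\dots,X_k;Y_1,\dots,Y_k)\le\sum_iI(X_i;Y_i).
$$
Adding the approximations gives (a). Gluing them along disjoint carriers of the $\mu_i$ gives (b).

For (c), the map $y\mapsto c^{1/q}\,y\circ S$ is an isometry of $L_q(c\,\mu\circ S^{-1})$ onto $L_q(\mu)$. The field $W\circ S$ is the sum of $W\circ S-W(S0)$, which has the law of $\lambda^HW$, and the random constant $W(S0)$. By Theorem \ref{t:sqrte}, the $\delta$--entropy of the latter is $O(\log(1/\delta))$. Now apply (a).\qed

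We also need a standard argument from renewal theory, given here in the form that we use.

\begin{lemma}\label{l:ren}
Let $p_1,\dots,p_m>0$ have sum one, and let $h_1,\dots,h_m>0$ be non--arithmetic. Let $F\ge0$ be bounded on a right half--line, with $\ee^{as}F(s)$ non--decreasing for some $a>0$. If $F(s)\le\sum_jp_jF(s-h_j)$ for large $s$, then $\lim_{s\to\infty}F(s)$ exists.
\end{lemma}

\pf The function $A(s):=\sum_jp_j\int_{s-h_j}^sF$ is eventually non--increasing, so it has a limit. Let $U:=\limsup F$ and choose $s_k\to\infty$ with $F(s_k)\to U$. The assumed inequality forces $F(s_k-h_j)\to U$ for each $j$. By induction, $F(s_k-x)\to U$ for every $x$ in the additive semigroup $\Gamma$ generated by the $h_j$.

Given $\eta>0$, non--arithmeticity provides $y_0$ such that $\Gamma$ meets $[y,y+\eta]$ for all $y\ge y_0$. By the monotonicity assumption, $\liminf_kF(s_k-y)\ge\ee^{-a\eta}U$ for these $y$. Apply Fatou's lemma to $A(s_k-y_0)$ and let $\eta\to0$. This gives $\lim A\ge U\sum_jp_jh_j$. Since $\limsup F=U$, it follows that $\eta^{-1}\int_{s-\eta}^sF\to U$ for $0<\eta\le\min h_j$. Finally, $F(s)\ge\ee^{-a\eta}\eta^{-1}\int_{s-\eta}^sF$, so $\liminf F\ge U$.\qed

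\pf[ of Theorem \ref{t:ss}] Lifshits, Linde and Shi \cite[Theorem 5.7]{LLS} proved that $\ph(\eps)\approx\eps^{-a}$. In particular $W$ is infinite--dimensional in $L_q(\mu)$, and $R_\mu(\eps)\approx\eps^{-a}$ by Theorem \ref{t:sqrte}. Under the strong open set condition $\mu(\Omega)=1$ (see \cite[Section 5]{LLS}), so the measures $\pi_j\,\mu\circ S_j^{-1}$ are mutually singular.

Put $p_j:=(\lambda_j^H\pi_j^{1/q})^\tau$ and $\theta_j:=p_j^{-1/a}>1$. Apply Lemma \ref{l:rules}(b) with the radii $p_j^{1/q}(\eps+\eps^2)$, and then part (c). By (\ref{tau}), for small $\eps$,
\begin{equation}\label{renew}
R_\mu(\eps+\eps^2)\le\sum_jR_\mu(\theta_j\eps)+C\log(1/\eps).
\end{equation}
To remove the term $\eps^2$, choose $L$ with $L(\theta_j-1)\ge1$ for all $j$, and put $\psi(\eps):=\eps-L\eps^2$. For small $\eps$, the number $\eps':=\eps-(L+1)\eps^2$ satisfies $\eps'+\eps'^2\le\psi(\eps)$ and $\theta_j\eps'\ge\psi(\theta_j\eps)$. Hence (\ref{renew}) at $\eps'$ gives
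$$
R_\mu(\psi(\eps))\le\sum_jR_\mu(\psi(\theta_j\eps))+C'\log(1/\eps).
$$
Set $h_j:=\log\theta_j$ and
$$
F(s):=\ee^{-as}R_\mu(\psi(\ee^{-s}))+\ee^{-as/2}.
$$
We have $\ee^{-ah_j}=p_j$ and $\sum_jp_j\ee^{ah_j/2}>1$. So the term $\ee^{-as/2}$ absorbs the error $C's\,\ee^{-as}$, and $F(s)\le\sum_jp_jF(s-h_j)$ for large $s$.

By Lemma \ref{l:ren}, $\eps^aR_\mu(\eps)$ converges to a limit $\kappa_\mu^a\in(0,\infty)$. Thus $D(u)\sim\kappa_\mu u^{-1/a}$, and Theorem \ref{t:code} completes the proof.\qed

\noindent{\bf Example:} Split $[0,1]^N$ into $2^N$ equal cubes, and split one of these into $3^N$ equal cubes. With the volumes as weights, Lebesgue measure on $[0,1]^N$ is self--similar with ratios $1/2$ and $1/6$. This system is non--arithmetic, and $a=N/H$, $1/\tau=H/N+1/q$. We denote the corresponding constant by $\kappa=\kappa(N,H,q)$.

\section{General measures}\label{s:gen}

\pf[ of Theorem \ref{t:zador}] Let $a=N/H$, so that $\tau/a+\tau/q=1$. Write $|A|$ for the volume of a set $A$ and $\Leb_A$ for Lebesgue measure restricted to $A$. Let $\oZ(\mu)$ and $\uZ(\mu)$ be the upper and lower limits of $(\eps^aR_\mu(\eps))^{\tau/a}$ as $\eps\to0$. We shall prove
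\begin{equation}\label{goal}
\oZ(\mu)=\uZ(\mu)=\kappa^\tau\int g^{\tau/q}.
\end{equation}
Then $u^{1/a}D(u)\to\kappa(\int g^{\tau/q})^{1/\tau}$, and Theorem \ref{t:code} applies. If $W$ happens to be finite--dimensional in $L_q(\mu)$, then $R_\mu(\eps)=O(\log(1/\eps))$, so $g=0$ by (\ref{goal}). In that case $e_{n,r}$ decays like a power of $n$, and the assertion holds as well.
\medskip

\noindent{\it Step 1. Basic rules.} Both $\oZ$ and $\uZ$ are monotone in $\mu$ and homogeneous of degree $\tau/q$. For mutually singular measures,
\begin{equation}\label{sub}
\oZ(\mu_1+\mu_2)\le\oZ(\mu_1)+\oZ(\mu_2),\qquad\uZ(\mu_1+\mu_2)\le\uZ(\mu_1)+\oZ(\mu_2).
\end{equation}
To see this, take $z_1,z_2$ slightly larger than the two terms on the right, and use Lemma \ref{l:rules}(b) with $\eps_i^q=\eps^qz_i/(z_1+z_2)$.

For a cube $Q$, and any $\mu$ carried by $Q$,
\begin{equation}\label{cube}
\oZ(\Leb_Q)=\uZ(\Leb_Q)=\kappa^\tau|Q|,\qquad\oZ(\mu)\le C\,|Q|^{\tau/a}\mu(Q)^{\tau/q},
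\end{equation}
where $C$ depends only on $N,H,q$. For the unit cube, the first relation is the example above. The second follows from $\|\cdot\|_{L_q(\mu)}\le\mu(Q)^{1/q}\|\cdot\|_\infty$, Theorem \ref{t:sqrte}, and the estimate $\ph(\eps)\preceq\eps^{-N/H}$ for $W$ in $C([0,1]^N)$ of Shao and Wang \cite{SW}. Other cubes are reduced to the unit cube by Lemma \ref{l:rules}(c) with $\delta=\eps^2$, applied to a similarity and to its inverse.
\medskip

\noindent{\it Step 2. Upper estimate.} A compact set $K$ can be covered by finitely many disjoint half--open cubes with total volume close to $|K|$. By (\ref{sub}), (\ref{cube}) and H\"older's inequality, $\oZ(\Leb_K)\le\kappa^\tau|K|$, and $\oZ(\mu)=0$ whenever $\mu$ is carried by a compact null set.

Given $\mu$ and $\eta>0$, inner regularity provides disjoint compact sets $K_0,\dots,K_k$ and numbers $c_i>0$ such that
$$
|K_0|=0,\qquad c_i\Leb_{K_i}\le\mu|_{K_i}\le(1+\eta)\,c_i\Leb_{K_i}\quad(1\le i\le k),
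$$
and the complement of their union has $\mu$--measure at most $\eta$. By (\ref{sub}) and (\ref{cube}),
$$
\oZ(\mu)\le\kappa^\tau(1+\eta)^{\tau/q}\int g^{\tau/q}+O(\eta^{\tau/q}).
$$
This proves the upper estimate in (\ref{goal}) for all $\mu$.

In particular, if a compact set $K$ lies in a cube $Q$, then $\oZ(\Leb_{Q\setminus K})\le\kappa^\tau|Q\setminus K|$. The second inequality in (\ref{sub}) now gives
\begin{equation}\label{compact}
\uZ(\Leb_K)\ge\kappa^\tau|K| .
\end{equation}

\noindent{\it Step 3. Superadditivity.} We claim that if $\mu_1,\dots,\mu_k$ are carried by disjoint compact sets $K_1,\dots,K_k$, then
\begin{equation}\label{super}
\uZ\Big(\sum_i\mu_i\Big)\ge\sum_i\uZ(\mu_i).
\end{equation}
Represent $W$ by means of a white noise $B$ on $\R^N$:
$$
W(t)=c\int\big(|t-x|^{H-N/2}-|x|^{H-N/2}\big)\,B(dx),
$$
with logarithms in place of the powers if $H=N/2$. Choose disjoint neighborhoods $U_i$ of the $K_i$, and let $X_i(t)$, $t\in K_i$, be the part of this integral taken over $U_i$. The fields $X_i$ are independent.

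For $s,t\in K_i$ and $x\notin U_i$, the kernels at $s$ and $t$ differ by at most $C|t-s|(1+|x|)^{H-N/2-1}$, which is square integrable in $x$. Thus the increments of $W-X_i$ on $K_i$ have variance at most $C|t-s|^2$. By \cite[Theorem 2.4]{LLS}, with H\"older exponent one and $\nu=\beta=0$, such a field satisfies $\ph(\eps)\preceq\eps^{-N}$ in $L_q(\mu_i)$. By Theorem \ref{t:sqrte}, its $\eps$--entropy is $o(\eps^{-a})$. Lemma \ref{l:rules}(a) shows that we may replace $W$ by $X_i$ on each $K_i$ without changing either side of (\ref{super}).

Let $X=(X_1,\dots,X_k)$, viewed in the $\ell_q$--sum of the spaces $L_q(\mu_i)$, and let $\|X-Y\|\le\eps$. Round each $\|X_i-Y_i\|$ up to a positive multiple $\eps_i$ of $\eta\eps$. The number of possible tuples $(\eps_i)$ depends only on $k$ and $\eta$, and each of them satisfies $(\sum_i\eps_i^q)^{1/q}\le(1+k\eta)\eps$. Apply Lemma \ref{l:mix} to the corresponding products of balls. For independent $X_i$ and any $Y'$ one has $I(X;Y')\ge\sum_iI(X_i;Y'_i)$. Therefore
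$$
R_X(\eps)\ge\min_{(\eps_i)}\sum_iR_{X_i}(\eps_i/\rho)-O(1)\ge(1-o(1))\,\rho^a\min_{(\eps_i)}\sum_i\uZ(\mu_i)^{a/\tau}\eps_i^{-a}-O(1).
$$
By H\"older's inequality the last sum is at least $(\sum_i\uZ(\mu_i))^{a/\tau}((1+k\eta)\eps)^{-a}$. Letting $\eps\to0$, and then $\eta\to0$ and $\rho\to1$, we get (\ref{super}).
\medskip

\noindent{\it Step 4. Lower estimate.} With $K_i$ and $c_i$ as in Step 2, monotonicity, (\ref{super}) and (\ref{compact}) give
$$
\uZ(\mu)\ge\kappa^\tau\sum_{i=1}^kc_i^{\tau/q}|K_i|\ge\kappa^\tau(1+\eta)^{-\tau/q}\int_{K_0\cup\dots\cup K_k}g^{\tau/q}.
$$
By H\"older's inequality, the integral of $g^{\tau/q}$ over the complement is $O(\eta^{\tau/q})$. Letting $\eta\to0$ proves (\ref{goal}).\qed

\section{$L_\infty$--norm}\label{s:sup}

\pf[ of Theorem \ref{t:sup}] The cube is covered by the non--arithmetic system in the example of Section \ref{s:ss}. So let $T$ be self--similar and non--arithmetic, and let $\mu$ be a self--similar measure with support $T$.

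Approximations glued from the pieces $S_j(T)$ need not be continuous, so we first enlarge the space. Let $E$ be the closed linear span in $L_\infty(\mu)$ of the functions $f\,\mathbf 1_{S(\Omega)}$, where $f\in C(T)$ and $S$ is the identity or a finite composition of the $S_j$. This space is separable and contains $C(T)$ isometrically. It is stable under gluing: if $y_1,\dots,y_m\in E$, then the function equal to $y_j\circ S_j^{-1}$ on $S_j(\Omega)$ for each $j$ belongs to $E$.

The quantization errors of $W$ in $E$ and in $C(T)$ coincide. Indeed, with $\chi_k(x):=\max(1-k|x|,0)$, the operators
$$
(A_ky)(t):=\frac{\int\chi_k(t-s)\,y(s)\,d\mu(s)}{\int\chi_k(t-s)\,d\mu(s)}
$$
map $E$ into $C(T)$ with norm one, and $A_kx\to x$ for $x\in C(T)$. For a finite set $C\subset E$ we have $\dist(W,A_kC)\le\dist(W,C)+\|W-A_kW\|_\infty$, and dominated convergence applies.

Put $a:=\dim T/H$ and $p_j:=\lambda_j^{\dim T}$, so that $\sum_jp_j=1$ and $\theta_j:=p_j^{-1/a}=\lambda_j^{-H}$. By \cite[Corollary 6.2]{LLS}, $\ph(\eps)\approx\eps^{-a}$. The proof of Lemma \ref{l:rules} applies in $E$, with the same radius on every piece. It shows that the $\eps$--entropy of $W$ in $E$ satisfies (\ref{renew}). The rest of the proof of Theorem \ref{t:ss} is unchanged.\qed

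\end{document}
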